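\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}
\hypersetup{colorlinks=true}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\co}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bS}{\mathbf S}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
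\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}

\title[Arakelov theory without resolution of singularities]{Non-archimedean Arakelov theory without resolution of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bloch, Gillet, and Soul\'e developed a theory of forms and Green currents on smooth projective varieties over a discretely valued field, assuming strong forms of resolution of singularities for their integral models.
We establish this theory, with rational coefficients, without any such assumption, and use it to attach an arithmetic Chow ring to every smooth projective variety over a number field.
The main step is the construction of a parametrix for $dd^c$ from a single regular alteration.
\end{abstract}

\maketitle

\section{Introduction}

The arithmetic Chow ring of Gillet-Soul\'e \cite{GS90} is attached to a regular scheme. To apply it to a smooth projective variety $X$ over a number field one needs a regular projective model of $X$, and such a model is not known to exist. The introduction to \cite{SABK} poses the problem of building an adelic theory, attached to $X$ itself, in which the finite places play the same role as the infinite ones.

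Bloch-Gillet-Soul\'e \cite{BGS} found the local form that such a theory should take. They define forms and currents at a finite place as limits of Chow groups of the special fibers of all regular models, and they prove analogues of the two analytic facts underlying \cite{GS90}: Green currents exist, and $dd^c$ satisfies elliptic regularity. Their results are conditional. They assume that every model is dominated by a regular one with normal crossings special fiber, and that morphisms between such models are dominated by sequences of blow-ups with regular centers. Over a $p$-adic field these statements are open in general. The purpose of this paper is to remove both assumptions.

The obvious substitute for resolution is de Jong's theory of alterations. An alteration changes the generic fiber, however, and each new model of $X$ may call for a new alteration. Since a current has a component on every model at once, one cannot simply move it to a fixed regular scheme and work there.

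Our approach is to work with all models, however singular, and to use one regular alteration $Z$ of one model to smooth currents. After a blow-up of the model, MacPherson's graph construction provides a way to pull back cycles to $Z$. A cycle on $Z$ is the same thing as a bivariant class, and taking its trace produces a form on $X$. We construct a kernel which shows that this operation is homotopic to the identity on all models simultaneously.

\subsection{Statement of the main results}

Let $R$ be an excellent discrete valuation ring with fraction field $K$ and residue field $k$, and let $X$ be a connected smooth projective $K$-variety of dimension $n$. A \emph{model} of $X$ is an integral projective $R$-scheme $Y$ with generic fiber $X$. Write $i: Y_0\to Y$ for the inclusion of the special fiber. All Chow groups $\CH$ and bivariant groups $A$ have rational coefficients.

Taking limits over all models, define
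\begin{align*}
A^{p,p}_{\cl}(X) &= \varinjlim A^p(Y_0), \\
\widetilde A^{p-1,p-1}(X) &= \varinjlim A^p(Y_0\to Y), \\
\widetilde D^{p-1,p-1}(X) &= \varprojlim \CH_{n+1-p}(Y_0).
\end{align*}
These are the analogues of closed forms, and of forms and currents modulo $\mathrm{Im}(\partial)+\mathrm{Im}(\overline\partial)$. In \S\ref{ss:groups} we define a space $D^{p,p}_{\cl}(X)$ of closed currents by duality, along with a commutative diagram
\begin{equation}\label{square}
\vcenter{\xymatrix{
{\widetilde A^{p-1,p-1}(X)} \ar[r]^-{dd^c}\ar[d] & {A^{p,p}_{\cl}(X)} \ar[d] \\
{\widetilde D^{p-1,p-1}(X)} \ar[r]^-{dd^c} & {D^{p,p}_{\cl}(X).}
}}
\end{equation}
Whenever regular models are cofinal, this is the diagram of \cite{BGS} formed with rational coefficients; see Remark \ref{rem:BGS}. A codimension $p$ cycle $V$ on $X$ has a closed current $\delta_V$, and a \emph{Green current} for $V$ is a $g\in\widetilde D^{p-1,p-1}(X)$ for which $dd^cg+\delta_V$ comes from $A^{p,p}_{\cl}(X)$.

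\begin{bigtheorem}\label{BigThmA}
The vertical arrows in \eqref{square} are injective, and the following statements hold.
\begin{enumerate}
\item If $g\in \widetilde D^{p-1,p-1}(X)$ and $dd^cg\in A^{p,p}_{\cl}(X)$, then $g\in\widetilde A^{p-1,p-1}(X)$.
\item There is a model $Y^\dagger$ such that every closed current has the form $\omega+dd^cg$ with $\omega\in A^p(Y^\dagger_0)$. In particular, every cycle on $X$ has a Green current.
\item The two rows of \eqref{square} have the same kernel and the same cokernel. If $Z$ is a regular alteration of a model of $X$, these are direct summands of the kernel and cokernel of
\[
i^*i_* : \CH_{n+1-p}(Z_0)\to A^p(Z_0).
\]
If $Z$ is a regular model of $X$, they are the entire kernel and cokernel.
\end{enumerate}
\end{bigtheorem}

From Theorem \ref{BigThmA} we obtain star products, pullbacks, and flat pushforwards of Green currents in every codimension.

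Now let $X$ be a connected smooth projective variety over a number field $F$. In \S\ref{ss:global} we define $\widehat{\CH}^p(X)_{\ad}$ as the group of codimension $p$ cycles equipped with a Green current at every place, almost all of them induced by a smooth model, modulo principal cycles.

\begin{bigtheorem}\label{BigThmB}
The star products at the places of $F$ make $\widehat{\CH}^*(X)_{\ad}$ into a commutative graded $\Q$-algebra. It has functorial pullback homomorphisms for all morphisms, and pushforwards for smooth morphisms.

If $\mathcal Y$ is a regular projective model of $X$ over $\co_F$, there is an injective ring homomorphism
\[
\widehat{\CH}^*(\mathcal Y)_\Q\to \widehat{\CH}^*(X)_{\ad}
\]
from its Gillet-Soul\'e arithmetic Chow ring. If regular models are cofinal, then $\widehat{\CH}^*(X)_{\ad}$ is the union of these subrings.
\end{bigtheorem}

\begin{remark}
The framework of \cite{BGS} is developed further in \cite{GS00} and \cite{Dub}. The recent adelic intersection theory of Gao \cite{Gao} allows limits of model classes, but its product at a finite place assumes that every model has a regular refinement, and that a strictly semistable model exists.

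Unconditional theories have been available for divisors since the work of Zhang \cite{Zhang}. There are also analytic theories of forms and currents on Berkovich spaces \cite{CLD,GK}, which need no regular models; the star product constructed in \cite{GK} has a divisor as one of its factors.
\end{remark}

\begin{remark}
The conditional results of \cite{BGS} have integer coefficients. We divide by the degrees of alterations and use Chern characters, and so we say nothing about torsion.
\end{remark}

\subsection{Outline of the paper}

In \S\ref{s:bivariant} we study bivariant classes on singular models. The ingredients are known. Duality between cycles and bivariant classes on a regular scheme goes back to Kleiman-Thorup \cite{Kleiman}, see also \cite{Vistoli}, and descent along proper surjections is used as in Kimura \cite{Kimura}. The use of flattening to extend perfect complexes comes from Kerz-Strunk-Tamme \cite{KST}; it also underlies Dahlhausen's theorem \cite{Dahl} that admissible Zariski-Riemann spaces have the $K$-theory one expects of regular schemes. Alterations have been used in place of regular models to define other invariants, such as integral motivic cohomology \cite{Scholl} and weight complexes \cite{GS09}.

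In \S\ref{s:currents} we prove Theorem \ref{BigThmA}. It follows from a pair of identities
\[
g=\bS g+\bG\, dd^cg \qquad\mbox{and}\qquad T=\bS T+dd^c\,\bG T,
\]
modeled on de Rham's regularization of currents. The operator $\bS$ takes currents to forms, and $\bG$ takes forms to forms. To construct $\bG$, we write $\bS$ as a correspondence between two variable models. On the generic fiber this correspondence is the diagonal, so it differs from the diagonal by a vertical class. That vertical class is unique for reasons of dimension. Uniqueness makes it compatible with change of model, and also makes it symmetric in the two variables. The symmetry is the reason that $\bG$ preserves forms.

In \S\ref{s:adelic} we identify cycles with Green currents with bivariant classes with supports, which can be multiplied and pulled back. Theorem \ref{BigThmB} then follows by the method of \S 4 of \cite{GS90}.

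\section{Bivariant classes on singular models}
\label{s:bivariant}

In this section we show that, in the limit over all models, bivariant classes have the basic properties that they would have on a regular model.

\subsection{Bivariant classes}

Until \S\ref{ss:global}, a \emph{scheme} is a quasi-projective $R$-scheme. The two fibers of a scheme $W$ are $W_K$ and $i:W_0\to W$. An integral scheme $V$ is \emph{vertical} if $V_K=\emptyset$, and is \emph{horizontal} otherwise. We grade cycles by
\[
\delta(V)=\begin{cases}\dim(V)&\mbox{if $V$ is vertical}\\ \dim(V_K)+1&\mbox{if $V$ is horizontal,}\end{cases}
\]
and use intersection theory over $R$ as in \S 20.1 of \cite{Fulton} or \cite{Stacks}. If all components of $W_K$ have $\delta\le j$, then every integral subscheme of $W$ with $\delta=j+1$ is vertical. In this case taking closures of cycles gives a decomposition
\begin{equation}\label{splitting}
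\CH_j(W)=Z_j(W_K)\oplus\CH_j(W_0).
\end{equation}

Given morphisms $W\to Y$ and $V\to Y$, write $W_V=W\times_YV$. A bivariant class $c\in A^p(W\to Y)$ is a collection of maps
\[
c\,\cap : \CH_j(V)\to\CH_{j-p}(W_V),
\]
one for each $V\to Y$ and each $j$, commuting with proper pushforward, flat pullback, and the Gysin maps of divisors. Set $A^p(Y)=A^p(Y\to Y)$. Such classes can be composed, pushed forward along proper $Y$-morphisms, and base changed, as in Chapter 17 of \cite{Fulton}. We write $c\cdot c'$ for composition, and often omit base changes from the notation. Flat pullbacks and refined Gysin maps are themselves bivariant classes. Call a class \emph{central} if, after any base change, it commutes with all bivariant classes.

Let $V\subset P$ be a closed subscheme, and let $E$ be a bounded complex of vector bundles on $P$, exact away from $V$. The graph construction defines localized Chern characters $\ch_r(E)\in A^r(V\to P)$. We need the following properties, for which see \S 18.1 and \S 20.1 of \cite{Fulton} and the sections on localized Chern classes in \cite{Stacks}.
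\begin{itemize}
\item They are compatible with base change, and multiplicative in $E$.
\item They are central. (The construction uses only projective pushforward, flat pullback, restriction to a divisor, and Chern classes of vector bundles.)
\item If $P$ is regular and integral, $V$ is integral of codimension $r$, and $E$ resolves $\co_V$, then $\ch_r(E)\cap[P]=[V]$.
\end{itemize}
Any morphism $V\to Y$ factors through a closed immersion into an open subscheme $P\subset\PP^m_Y$. For $E$ as above, denote by
\begin{equation}\label{relative ch}
\gamma_p(E)\in A^p(V\to Y)
\end{equation}
flat pullback along $P\to Y$ followed by $\ch_{m+p}(E)$. This class is central.

\begin{proposition}\label{prop:duality}
If $Z$ is regular and integral, then for every $W\to Z$ the map $c\mapsto c\cap[Z]$ is an isomorphism
\[
A^p(W\to Z)\cong\CH_{\delta(Z)-p}(W),
\]
and every element of $A^p(W\to Z)$ is central.
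\end{proposition}

\begin{proof}
Let $V\to Z$ be a morphism with $V$ integral, and embed $V\subset P\subset\PP^m_Z$ as above. As $P$ is regular and quasi-projective, $\co_V$ has a finite resolution by vector bundles. Thus \eqref{relative ch} provides a central class $\gamma_V\in A^*(V\to Z)$ with $\gamma_V\cap[Z]=[V]$. Applying this to the integral closed subschemes of $W$ shows that the central classes already surject onto the Chow group. If $c\cap[Z]=0$, then
\[
c\cap[V]=c\cap\gamma_V\cap[Z]=\gamma_V\cap c\cap[Z]=0
\]
for every integral $V\to Z$, and so $c=0$.
\end{proof}

Denote the inverse isomorphism by $\alpha\mapsto\alpha^\sharp$. For a proper $Z$-morphism $h:W\to W'$ and a class $\beta\in A^*(W''\to W)$, evaluation on $[Z]$ shows that
\begin{equation}\label{sharp rules}
(h_*\alpha)^\sharp=h_*\alpha^\sharp\qquad\mbox{and}\qquad(\beta\cap\alpha)^\sharp=\beta\cdot\alpha^\sharp .
\end{equation}

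\begin{remark}\label{rem:products}
If $Z$ is smooth over $K$, then $\alpha^\sharp\cap\alpha'$ is the refined product of \S 8.1 of \cite{Fulton}, because refined product with $\alpha$ is a bivariant class taking $[Z]$ to $\alpha$.

For any regular $Z$, and classes supported on closed subsets, $\alpha^\sharp\cap\alpha'$ is the product with supports used in \S 4.1 of \cite{GS90}. Indeed, that product is induced by the tensor product on the graded pieces of $K$-theory with supports. The map $E\mapsto\ch(E)\cap[Z]$ is multiplicative, and takes $\co_V$ to $[V]$ plus terms of lower dimension.
\end{remark}

A \emph{regular alteration} of an integral scheme $V$ is a projective, surjective, generically finite morphism $Z\to V$ with $Z$ regular and integral. One always exists, by de Jong \cite{dJ96,dJ97}; see Theorem 1.2.5 of \cite{Temkin} for a statement covering all excellent $R$.

\begin{corollary}\label{cor:descent}
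Every bivariant class is central. If $f:Z\to Y$ is projective and surjective, then $f^*:A^p(W\to Y)\to A^p(W_Z\to Z)$ is injective.
\end{corollary}

\begin{proof}
An identity between bivariant classes can be tested on the fundamental classes of integral schemes $V$. As our coefficients are rational, we may replace $V$ by any integral scheme that is projective and generically finite onto it. For the first claim take a regular alteration, and use Proposition \ref{prop:duality}. For the second take a suitable closed subscheme of $V\times_YZ$.
\end{proof}

From now on we interchange bivariant classes without comment.

\subsection{Extension from the generic fiber}

Write $Y'\ge Y$ if the identity of $X$ extends to a morphism of models $Y'\to Y$. This makes the models into a directed set. For a scheme $W$ over a model $Y$, define
\[
\cA^p(W)=\varinjlim_{Y'\ge Y}A^p(W_{Y'}\to Y')\qquad\mbox{and}\qquad
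\cD^p(W)=\varprojlim_{Y'\ge Y}\CH_{n+1-p}(W_{Y'}),
\]
using base change and proper pushforward, respectively. Neither group changes if $W\to Y$ is replaced by $W_{Y'}\to Y'$. There is a map
\begin{equation}\label{class to current}
\cA^p(W)\to\cD^p(W),\qquad c\mapsto[c],
\end{equation}
characterized by $[c]_{Y'}=c\cap[Y']$ for all $Y'$ on which $c$ is defined.

\begin{lemma}\label{lem:extension}
The map $\cA^p(W)\to\CH_{n+1-p}(W_K)$ defined by $c\mapsto c\cap[X]$ is surjective.
\end{lemma}

\begin{proof}
Using pushforward, we may assume that $W$ is integral and horizontal with $\delta(W)=n+1-p$, and we must lift $[W_K]$. Embed $W\subset P\subset\PP^m_Y$ as above. As $P_K$ is regular, there is an exact sequence
\[
0\to\mathcal F\to E_r\to\cdots\to E_0\to\co_W\to0
\]
in which the $E_j$ are vector bundles on $P$, and the coherent sheaf $\mathcal F$ is locally free on $P_K$. In particular $\mathcal F$ is flat over the open subscheme $X\subset Y$.

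By the flattening theorem, Th\'eor\`eme 5.2.2 of Part I of \cite{RG}, there is a blow-up $Y'\to Y$ with center disjoint from $X$ such that the strict transform $\mathcal F'$ of $\mathcal F$ is flat over $Y'$. It is the quotient of the pullback of $\mathcal F$ by its $R$-torsion. The pullbacks $E_j'$ have no $R$-torsion, so we obtain a complex
\[
0\to\mathcal F'\to E'_r\to\cdots\to E'_0\to0
\]
on $P_{Y'}$. It resolves $\co_{W_K}$ on the generic fiber. It is exact away from $W_{Y'}$, because the original sequence is locally split away from $W$.

The morphism $P_{Y'}\to Y'$ is smooth of relative dimension $m$. Hence an $m^{\mathrm{th}}$ syzygy of $\mathcal F'$ is flat over $Y'$ and locally free on every fiber, and so is locally free. Replacing $\mathcal F'$ by the resulting finite resolution gives a bounded complex $E$ of vector bundles with the same homology as before. The class $\gamma_p(E)\in A^p(W_{Y'}\to Y')$ takes $[X]$ to $[W_K]$.
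\end{proof}

\subsection{The trace along an alteration}
\label{ss:trace}

Fix a model $Y$ and a regular alteration $f:Z\to Y$ of degree $d$. We use the same letter $f$ for all of its base changes. By Lemma \ref{lem:extension} we may choose a model $Y^\dagger\ge Y$ and a class
\begin{equation}\label{theta}
\theta\in A^0(Z_{Y^\dagger}\to Y^\dagger)\qquad\mbox{with}\qquad\theta\cap[X]=[Z_K].
\end{equation}

\begin{lemma}\label{lem:theta}
The pushforward of $\theta\cap[Y^\dagger]$ to $Z$ is $[Z]$, and $f_*\theta=d$ in $A^0(Y^\dagger)$.
\end{lemma}

\begin{proof}
The group $\CH_{n+1}(Z)$ is spanned by $[Z]$, so the first claim can be checked on the generic fiber. For the second, let $Z'\to Y^\dagger$ be a regular alteration. Then $(f_*\theta)\cap[Z']=\lambda[Z']$ for some $\lambda\in\Q$. Pushing forward to $Y^\dagger$ and restricting to $X$ shows that $\lambda=d$. Now apply Proposition \ref{prop:duality} and Corollary \ref{cor:descent}.
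\end{proof}

For $W\to Y$ and $\beta\in A^p(W_Z\to Z)$, define $\tr(\beta)\in A^p(W_{Y^\dagger}\to Y^\dagger)$ by
\begin{equation}\label{trace}
\tr(\beta)\cap\alpha=\frac1d\,f_*(\beta\cap\theta\cap\alpha).
\end{equation}
The same formula defines $\tr:A^p(Z_0)\to A^p(Y_0^\dagger)$. For $c\in A^p(W\to Y)$, Lemma \ref{lem:theta} shows that $\tr(f^*c)$ is the base change of $c$ to $Y^\dagger$.

\begin{proposition}\label{prop:limit}
The map \eqref{class to current} is injective, and the sequence
\[
\cA^p(W_0)\xrightarrow{i_*}\cA^p(W)\to\CH_{n+1-p}(W_K)\to0
\]
is exact. If all components of $W_K$ have $\delta\le n+1-p$, then $i_*$ is injective.
\end{proposition}

\begin{proof}
Fix $c\in\cA^p(W)$. After replacing $Y$ we may assume that $c\in A^p(W\to Y)$, and we then choose $Z$ and $\theta$ as above.

If $[c]=0$, then $c\cap\theta\cap[Y^\dagger]=\theta\cap c\cap[Y^\dagger]=0$. Pushing forward to $W_Z$ gives $c\cap[Z]=0$. Hence $f^*c=0$, and so $c=0$.

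Suppose instead that $c\cap[X]=0$. As $X$ is regular, the base change of $c$ to $X$ vanishes. Therefore $c\cap[Z]$ vanishes on the generic fiber, and equals $i_*\alpha$ for a class $\alpha$ on the special fiber of $W_Z$. It follows that $f^*c=i_*\alpha^\sharp$, and so $c=i_*\tr(\alpha^\sharp)$ in $\cA^p(W)$. Together with Lemma \ref{lem:extension}, this proves exactness.

The last claim follows from the first and \eqref{splitting}.
\end{proof}

\section{Forms and currents}
\label{s:currents}

We now construct the diagram \eqref{square}, and prove Theorem \ref{BigThmA}.

\subsection{Closed currents}
\label{ss:groups}

In the notation of the previous section,
\[
\widetilde A^{p-1,p-1}(X)=\cA^p(Y_0)\qquad\mbox{and}\qquad\widetilde D^{p-1,p-1}(X)=\cD^p(Y_0)
\]
for any model $Y$. The left vertical arrow of \eqref{square} is the injection \eqref{class to current}.

In \cite{BGS}, closed currents are elements of the inverse limit of the groups $A^p(Y_0)$. There are no pushforward maps between these groups when the models are singular, so we define a closed current by its values on forms instead.

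\begin{definition}
A \emph{test class} on a model $Y$ is an element $\eta\in A^q(W\to Y)$, where $q\in\mathbb Z$ and $W$ is a $Y_0$-scheme. Denote by $D^p(Y)$ the space of rules $T$ assigning to every test class an element
\[
T(\eta)\in\CH_{n+1-p-q}(W),
\]
linearly in $\eta$, in such a way that
\begin{equation}\label{current rules}
T(h_*\eta)=h_*T(\eta)\qquad\mbox{and}\qquad T(\beta\cdot\eta)=\beta\cap T(\eta)
\end{equation}
for all proper $Y_0$-morphisms $h:W\to W'$ and all $\beta\in A^*(W''\to W)$.
\end{definition}

For a morphism of models $\pi:Y'\to Y$, define $\pi_*:D^p(Y')\to D^p(Y)$ by $(\pi_*T)(\eta)=\pi_*T(\pi^*\eta)$. The space of \emph{closed currents} is
\[
D^{p,p}_{\cl}(X)=\varprojlim D^p(Y).
\]

There are two sources of closed currents. First, a class $\omega\in A^p(Y_0)$ defines one by
\[
[\omega]_{Y'}(\eta)=\omega\cap\eta\cap[Y']\qquad\mbox{for }Y'\ge Y.
\]
This is the right vertical arrow of \eqref{square}. Second, a class $\alpha\in\CH_{n+1-p}(Y)$ defines the rule $\eta\mapsto\eta\cap\alpha$. This is compatible with pushforward, and so gives a map
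\begin{equation}\label{cycle to current}
\cD^p(Y)\to D^{p,p}_{\cl}(X).
\end{equation}
For a codimension $p$ cycle $V$ on $X$, let $\delta_V$ be the image under \eqref{cycle to current} of the system of closures of $V$. For $g\in\widetilde D^{p-1,p-1}(X)$, let $dd^cg$ be the image of $i_*g$. Explicitly,
\[
(dd^cg)_Y(\eta)=\eta\cap g_Y .
\]

If $W\subset Y$ is closed, the \emph{curvature} $\omega(c)\in A^{p,p}_{\cl}(X)$ of a class $c\in\cA^p(W)$ is obtained by pushing $c$ forward to $\cA^p(Y)$ and restricting to the special fiber. Since $\eta\cap c\cap[Y']=c\cap\eta\cap[Y']$, we find that
\begin{equation}\label{curvature}
\mbox{the image of $[c]$ in $D^{p,p}_{\cl}(X)$ is $[\omega(c)]$.}
\end{equation}
The top arrow of \eqref{square} is $c\mapsto\omega(c)$ for $W=Y_0$, and \eqref{curvature} says that the diagram commutes.

\begin{remark}\label{rem:BGS}
Suppose $Y$ is regular. Then $A^p(Y_0\to Y)\cong\CH_{n+1-p}(Y_0)$, and under this identification $dd^c=i^*i_*$. Moreover $A^p(Y_0)\cong D^p(Y)$: by \eqref{sharp rules}, the inverse takes $T$ to the bivariant class $\alpha\mapsto T(\alpha^\sharp)$.

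If $\pi:Y'\to Y$ is a morphism of regular models, then $[Y']^\sharp$ is the refined Gysin map $\pi^!$, as both take $[Y]$ to $[Y']$. Our transition maps for $\widetilde A$ and $D_{\cl}$ therefore become $\pi^!$ and the Gysin pushforward, which are the ones used in \cite{BGS}.
\end{remark}

\subsection{The smoothing operator}

For the rest of \S\ref{s:currents} we fix $f:Z\to Y$, $Y^\dagger$, and $\theta$ as in \S\ref{ss:trace}. Unlabeled fiber products are taken over $Y$.

The class $\theta$ allows us to pull back currents to $Z$. For $g\in\widetilde D^{p-1,p-1}(X)$, let
\[
f^*g\in\CH_{n+1-p}(Z_0)
\]
be the pushforward of $\theta\cap g_{Y^\dagger}$ along $Z\times Y_0^\dagger\to Z_0$.

Now take $T\in D^{p,p}_{\cl}(X)$. If $W$ is a $Z_0$-scheme and $\alpha\in\CH_j(W)$, then $\alpha^\sharp\cdot\theta\in A^{n+1-j}(W\times Y^\dagger\to Y^\dagger)$ is a test class, and we set
\begin{equation}\label{pullback T}
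f^*T\cap\alpha=\pr_{1*}T_{Y^\dagger}(\alpha^\sharp\cdot\theta)\in\CH_{j-p}(W).
\end{equation}
By \eqref{sharp rules} and \eqref{current rules} this operation commutes with proper pushforward and with all bivariant classes, so it defines $f^*T\in A^p(Z_0)$. In both constructions $Y^\dagger$ can be replaced by any larger model without changing the result.

\begin{lemma}\label{lem:pullback}
We have $f^*(dd^cg)=i^*i_*(f^*g)$. If $\omega\in A^p(Y_0)$, then $f^*[\omega]$ is the usual pullback of $\omega$ to $Z_0$.
\end{lemma}

\begin{proof}
For $\alpha$ as above,
\[
f^*(dd^cg)\cap\alpha=\pr_{1*}(\alpha^\sharp\cap\theta\cap g_{Y^\dagger})=\alpha^\sharp\cap f^*g=(f^*g)^\sharp\cap\alpha .
\]
Similarly, using Lemma \ref{lem:theta},
\[
f^*[\omega]\cap\alpha=\pr_{1*}(\omega\cap\alpha^\sharp\cap\theta\cap[Y^\dagger])=\omega\cap\alpha^\sharp\cap[Z]=\omega\cap\alpha.\qedhere
\]
\end{proof}

If $[\omega]=0$, the lemma and Corollary \ref{cor:descent} imply that $\omega=0$. As the model $Y$ was arbitrary, the right vertical arrow of \eqref{square} is injective. We may therefore regard forms as currents.

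\begin{definition}
The \emph{smoothing operator} is defined on the two kinds of currents by
\[
\bS g=\tr\big((f^*g)^\sharp\big)\in A^p(Y_0^\dagger\to Y^\dagger)\qquad\mbox{and}\qquad\bS T=\tr(f^*T)\in A^p(Y_0^\dagger).
\]
\end{definition}

\subsection{The homotopy formula}

The following theorem contains all of our local results.

\begin{theorem}\label{thm:homotopy}
There is a linear map $\bG:D^{p,p}_{\cl}(X)\to\widetilde D^{p-1,p-1}(X)$ with the following properties.
\begin{enumerate}
\item For all $g\in\widetilde D^{p-1,p-1}(X)$ we have $g=\bS g+\bG\,dd^cg$.
\item For all $T\in D^{p,p}_{\cl}(X)$ we have $T=\bS T+dd^c\,\bG T$.
\item It takes $A^{p,p}_{\cl}(X)$ into $\widetilde A^{p-1,p-1}(X)$.
\end{enumerate}
\end{theorem}

We postpone the proof to \S\ref{ss:proof}, and explain the consequences now.

\begin{proof}[Proof of Theorem \ref{BigThmA}]
We have already seen that the vertical arrows are injective. The first claim follows from parts (1) and (3) of Theorem \ref{thm:homotopy}. The second follows from part (2), which also shows that $-\bG\delta_V$ is a Green current for $V$. These two claims imply that the rows of \eqref{square} have the same kernel and cokernel.

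Regard $dd^c$ and $i^*i_*:\CH_{n+1-p}(Z_0)\to A^p(Z_0)$ as complexes with two terms. Lemma \ref{lem:pullback} says that $f^*$ is a morphism of complexes. So is the trace, since it is given by \eqref{trace} on both terms. Their composition $\bS$ is homotopic to the identity, which exhibits the kernel and cokernel of $dd^c$ as direct summands.

If $Z$ is a regular model, take $Y=Y^\dagger=Z$ and $\theta=1$. By Remark \ref{rem:BGS}, $f^*$ is then the projection of a current to its component on $Z$, and the trace is the natural map to the direct limit. Their composition in the other order is the identity, so they are inverse homotopy equivalences.
\end{proof}

\begin{corollary}\label{cor:harmonic}
If $Y$ is a regular model, $dd^cg=0$, and $g_Y=0$, then $g=0$.
\end{corollary}

\begin{proof}
Take $Z=Y^\dagger=Y$ and $\theta=1$. Then $\bS g=0$, and we apply part (1) of Theorem \ref{thm:homotopy}.
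\end{proof}

\subsection{The Green kernel}

The letters $M$ and $N$ will denote models dominating $Y^\dagger$. Regarding $M$ simply as a $Y$-scheme, we have the group
\[
\cA^0(M)=\varinjlim_NA^0(M\times N\to N).
\]
Note that the generic fiber of $M\times N$ is $X$.

We define two elements of this group. The first, denoted $\Delta_M$, is the pushforward of $1\in A^0(M)$ along the diagonal $M\to M\times M$. For the second, set
\[
\theta_M=\theta\cap[M]\in\CH_{n+1}(M\times Z).
\]
As $Z$ is regular this determines $\theta_M^\sharp\in A^0(M\times Z\to Z)$, and we define
\[
\kappa_M=\tr(\theta_M^\sharp)\in A^0(M\times Y^\dagger\to Y^\dagger).
\]
By \eqref{theta}, the restriction of $\theta_M$ to the generic fiber is $[Z_K]$. Thus
\[
\kappa_M\cap[X]=\frac1d\,f_*(\theta_M^\sharp\cap[Z_K])=\frac1d\,f_*[Z_K]=[X]=\Delta_M\cap[X].
\]
By Proposition \ref{prop:limit} there is a \emph{unique} class $G_M\in\cA^0(M_0)$ such that
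\begin{equation}\label{kernel}
i_*G_M=\Delta_M-\kappa_M .
\end{equation}
Denote by $G_{M,N}\in\CH_{n+1}(M_0\times N_0)$ the component of $[G_M]$ on $N$.

\begin{proposition}\label{prop:kernel}
If $M'\ge M$, the pushforward of $G_{M'}$ to $\cA^0(M_0)$ is $G_M$. For all $M$ and $N$, exchanging the two factors takes $G_{M,N}$ to $G_{N,M}$.
\end{proposition}

\begin{proof}
Pushforward along $M'\to M$ takes $\Delta_{M'}$ to $\Delta_M$. It takes $\theta_{M'}$ to $\theta_M$, and hence $\kappa_{M'}$ to $\kappa_M$. The first claim follows from the uniqueness in \eqref{kernel}.

Let $\overline X$ be the closure of $X$ in $M\times N$. Taking the component of \eqref{kernel} on $N$, and using $\theta\cap[N]=\theta_N^\sharp\cap[Z]$, gives
\[
i_*G_{M,N}=[\overline X]-\frac1d\,f_*\big(\theta_M^\sharp\cap\theta_N^\sharp\cap[Z]\big)\in\CH_{n+1}(M\times N).
\]
The right hand side is symmetric in $M$ and $N$, and $i_*$ is injective by \eqref{splitting}.
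\end{proof}

For example, suppose $n=1$, that $Z=Y$ is regular, and that $M=N$ is the blow-up of $Y$ at a $k$-point, with exceptional curve $E$. Then $G_{M,M}=-[E\times_kE]$, and the resulting operator inverts the intersection matrix of $E$.

\subsection{Proof of Theorem \ref{thm:homotopy}}
\label{ss:proof}

Given $M$, choose $N\ge M$ large enough that $G_M$ is represented by a class in $A^0(M_0\times N\to N)$, and that \eqref{kernel} holds on $N$. Then $G_M$ is a test class on $N$, and for a closed current $T$ we define
\[
(\bG T)_M=\pr_{1*}T_N(G_M)\in\CH_{n+1-p}(M_0).
\]
The compatibility of the components of $T$ makes this independent of $N$. By Proposition \ref{prop:kernel} and \eqref{current rules}, these classes are compatible with pushforward as $M$ varies. They therefore define $\bG T\in\widetilde D^{p-1,p-1}(X)$.

\begin{proof}[Proof of part (1)]
The class $g_N$ lives on $N_0$, and $M\times N_0=M_0\times N_0$. Hence $G_M$ and $i_*G_M$ have the same effect on it, and
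\[
(\bG\,dd^cg)_M=\pr_{1*}(G_M\cap g_N)=\pr_{1*}(\Delta_M\cap g_N)-\pr_{1*}(\kappa_M\cap g_N).
\]
The first term on the right is the pushforward of $g_N$ to $M_0$, which is $g_M$. In the second term we may push forward from $Z\times N_0$ to $Z_0$ before applying $\theta_M^\sharp$. This gives
\begin{align*}
\pr_{1*}(\kappa_M\cap g_N)&=\frac1d\,f_*\big(\theta_M^\sharp\cap f^*g\big)\\
&=\frac1d\,f_*\big((f^*g)^\sharp\cap\theta\cap[M]\big)=\bS g\cap[M].\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of part (2)]
Fix a test class $\eta\in A^q(W\to M)$, and let it act on schemes over $M\times N$ through the first projection. Since $W$ lies over $M_0$, we have $\eta\cdot G_M=\eta\cdot i_*G_M$ in $A^q(W\times N\to N)$. Using \eqref{current rules} and \eqref{kernel},
\begin{align}
(dd^c\,\bG T)_M(\eta)&=\eta\cap\pr_{1*}T_N(G_M)\nonumber\\
&=\pr_{1*}T_N(\eta\cdot\Delta_M)-\pr_{1*}T_N(\eta\cdot\kappa_M).\label{two terms}
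\end{align}

Write $\pi:N\to M$ for the morphism of models. The class $\eta\cdot\Delta_M$ is the pushforward of $\pi^*\eta$ along $W\times_MN\to W\times N$. The first term of \eqref{two terms} is therefore $\pi_*T_N(\pi^*\eta)=T_M(\eta)$.

For the second term, set
\[
\alpha=\eta\cap\theta_M=\theta\cap\eta\cap[M]\in\CH_*(W\times Z).
\]
By \eqref{sharp rules} we have $\eta\cdot\theta_M^\sharp=\alpha^\sharp$, and so $\eta\cdot\kappa_M=d^{-1}f_*(\alpha^\sharp\cdot\theta)$. Applying the definition \eqref{pullback T} to the $Z_0$-scheme $W\times Z$, we find
\[
\pr_{1*}T_N(\eta\cdot\kappa_M)=\frac1d\,f_*(f^*T\cap\alpha)=\tr(f^*T)\cap\eta\cap[M].
\]
This is the value of $[\bS T]_M$ on $\eta$, as required.
\end{proof}

\begin{proof}[Proof of part (3)]
Now fix a model $N\ge Y^\dagger$ and a class $\omega\in A^p(N_0)$. For any $M$, computing on a sufficiently large model and pushing forward to $N$ shows that
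\[
(\bG[\omega])_M=\pr_{1*}(\omega\cap G_{M,N}).
\]
By the symmetry in Proposition \ref{prop:kernel}, this is $\pr_{2*}(\omega\cap G_{N,M})$. In both expressions $\omega$ acts through the factor $N_0$.

Choose a model $N'$ on which $G_N$ is defined, and set
\[
\psi=\pr_{2*}(\omega\cdot G_N)\in A^p(N_0'\to N').
\]
For every $M\ge N'$ we have $G_{N,M}=G_N\cap[M]$, and hence $(\bG[\omega])_M=\psi\cap[M]$. In other words, $\bG[\omega]=[\psi]$.
\end{proof}

\section{Adelic arithmetic Chow groups}
\label{s:adelic}

We first construct the operations on Green currents over a discrete valuation ring, and then combine them over all places of a number field.

\subsection{Star products}
\label{ss:star}

Let $\Sigma\subset X$ be a closed subset of codimension at least $p$, and denote by $\Sigma^Y\subset Y$ the union of its closure with $Y_0$. Its preimage in a larger model $Y'$ is $\Sigma^{Y'}$. By \eqref{splitting}, an element of $\cD^p(\Sigma^Y)$ is the same as a pair $(V,g)$, in which $V$ is a codimension $p$ cycle supported on $\Sigma$ and $g\in\widetilde D^{p-1,p-1}(X)$. Enlarging $\Sigma$ does not change the pair.

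\begin{proposition}\label{prop:green}
The current $g$ is a Green current for $V$ if and only if $(V,g)=[c]$ for some $c\in\cA^p(\Sigma^Y)$. In this case $c$ is unique, and
\[
dd^cg+\delta_V=\omega(c).
\]
\end{proposition}

\begin{proof}
Uniqueness follows from Proposition \ref{prop:limit}, and the Green equation for $[c]$ is \eqref{curvature}. Conversely, suppose $g$ is a Green current for $V$. Lemma \ref{lem:extension} provides a $c'\in\cA^p(\Sigma^Y)$ with $[c']=(V,g')$ for some $g'$. Then $dd^c(g-g')$ is a form, so $g-g'$ is a form by Theorem \ref{BigThmA}. Adding this form to $c'$ gives the desired $c$.
\end{proof}

Suppose $(V,g)=[c]$ and $(V',g')=[c']$, where $V$ and $V'$ have codimensions $p$ and $p'$, and their supports $\Sigma$ and $\Sigma'$ meet properly. The composition $c\cdot c'$ lies in $\cA^{p+p'}((\Sigma\cap\Sigma')^Y)$, and its generic fiber is $V\cdot V'$ by Remark \ref{rem:products}. Define the \emph{star product} by
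\[
(V\cdot V',g\star g')=[c\cdot c'].
\]

Next suppose that $\phi:X'\to X$ is a morphism of connected smooth projective varieties, and that $\phi^{-1}(\Sigma)$ has codimension at least $p$. Choose a model $Y$ on which $c$ is defined, and extend $\phi$ to a morphism $Y'\to Y$ from a model of $X'$. Define the \emph{pullback} by
\[
(\phi^*V,\phi^*g)=[\phi^*c].
\]

As these operations are composition and base change of bivariant classes, the star product is commutative and associative, and pullback is functorial and respects star products, whenever the supports involved have the expected codimension.

For any $\phi$, pushing forward cycles on models takes a pair $(V',g')$ on $X'$ to a pair $(\phi_*V',\phi_*g')$ on $X$.

\begin{lemma}\label{lem:pushforward}
If $\phi$ is flat and $g'$ is a Green current for $V'$, then $\phi_*g'$ is a Green current for $\phi_*V'$.
\end{lemma}

\begin{proof}
Write $(V',g')=[c']$, with $c'$ defined on a model $Y'$ mapping to a model $Y$ of $X$. By the flattening theorem we may assume that $Y'\to Y$ is flat. Let $c$ be the bivariant class on $Y$ given by flat pullback, followed by $c'$, followed by pushforward. For every $M\ge Y$ the scheme $Y'\times_YM$ is a model of $X'$. Thus
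\[
c\cap[M]=\phi_*\big(c'\cap[Y'\times_YM]\big)
\]
is the component of $(\phi_*V',\phi_*g')$ on $M$.
\end{proof}

\subsection{Principal cycles}

A \emph{$K_1$-chain} on $X$ is a finite collection $u=(u_W)$ of nonzero rational functions on integral subvarieties $W\subset X$ of codimension $p-1$. Denote by $\dv_Y(u)$ the sum of the divisors of the $u_W$ on the closures of the $W$ in a model $Y$. These cycles are compatible with pushforward, and so define a pair
\[
\widehat\dv(u)=(\dv(u),g_u).
\]
Each $\dv_Y(u)$ is trivial in $\CH_{n+1-p}(Y)$. Hence $dd^cg_u+\delta_{\dv(u)}=0$, and $g_u$ is a Green current.

Let $\Gamma_W\subset X\times\PP^1$ be the closure of the graph of $u_W$, and let $\Sigma(u)\subset X$ be the union of the fibers of all the $\Gamma_W$ over $0$ and $\infty$. It has codimension at least $p$, and contains the support of $\dv(u)$.

Suppose $h:Q\to X$ is a morphism from an integral projective $K$-variety, such that $h^{-1}(\Sigma(u))$ has codimension at least $p$. For each $W$, choose a cycle $\Gamma'_W$ on
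\[
\Gamma_W\times_XQ\subset Q\times\PP^1
\]
representing the refined product of $[\Gamma_W]$ and $[Q]$ over $X$. For reasons of dimension, none of its components lies over $0$ or $\infty$. Taking the norm of the coordinate of $\PP^1$ from each component to its image in $Q$, and discarding the components whose image has smaller dimension, we obtain a $K_1$-chain $h^*u$ on $Q$. This is the construction of \S 4.2.5 and \S 4.4.2 of \cite{GS90}.

\begin{lemma}\label{lem:principal}
Write $\widehat\dv(u)=[c]$ with $c\in A^p(\Sigma(u)^Y\to Y)$. If $h$ extends to $h:P\to Y$, where $P$ is integral and projective with generic fiber $Q$, then
\[
c\cap[P]=\dv_P(h^*u)\in\CH_*\big(h^{-1}(\Sigma(u)^Y)\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:extension} there are $M\ge Y$ and $\xi\in A^*(P_M\to M)$ with $\xi\cap[X]=[Q]$. As in Lemma \ref{lem:theta}, the projection $\pr:P_M\to P$ takes $\xi\cap[M]$ to $[P]$. Therefore
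\[
c\cap[P]=\pr_*(\xi\cap c\cap[M])=\pr_*(\xi\cap\dv_M(u)).
\]

Let $\overline\Gamma_W$ be the closure of $\Gamma_W$ in $\PP^1_M$. The cycle $\dv_M(u_W)$ is the pushforward of the difference of the restrictions of $[\overline\Gamma_W]$ to $0$ and $\infty$, and $\xi$ commutes with these operations. On the generic fiber $\xi\cap[\overline\Gamma_W]$ is the class of $\Gamma'_W$, by Remark \ref{rem:products}. Thus
\[
\xi\cap[\overline\Gamma_W]=\overline{\Gamma'_W}+\epsilon_W
\]
for some vertical class $\epsilon_W$.

The closures $\overline{\Gamma'_W}$ contribute $\dv_P(h^*u)$, by the formula for the pushforward of a principal divisor (Proposition 1.4 and \S 20.1 of \cite{Fulton}). The class $\epsilon_W$ pushes forward to a class on $\PP^1_{P_0}$, whose restrictions to $0$ and $\infty$ agree in $\CH_*(P_0)$. As $h^{-1}(\Sigma(u)^Y)$ contains $P_0$, it contributes nothing.
\end{proof}

For a cycle $V'$ meeting $\Sigma(u)$ properly, denote by $u\cdot V'$ the $K_1$-chain on $X$ obtained by applying $h^*$ to the inclusions of the components of $V'$, and summing with multiplicities.

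\begin{corollary}\label{cor:principal}
If $\phi:X'\to X$ is a morphism of connected smooth projective varieties and $\phi^{-1}(\Sigma(u))$ has codimension at least $p$, then $\phi^*g_u=g_{\phi^*u}$. If $V'$ meets $\Sigma(u)$ properly, then $g_u\star g'=g_{u\cdot V'}$ for every Green current $g'$ for $V'$.
\end{corollary}

\begin{proof}
For the first claim, apply Lemma \ref{lem:principal} to all sufficiently large models of $X'$. For the second, the component of the product on a large model $M$ is
\[
c\cap\overline{V'}+c\cap g'_M.
\]
The lemma identifies the first term with $\dv_M(u\cdot V')$. The second term is $\omega(c)\cap g'_M$, which vanishes because $\omega(c)=0$.
\end{proof}

\subsection{Arithmetic cycles over a number field}
\label{ss:global}

Now let $X$ be a connected smooth projective variety over a number field $F$. For each finite place $v$, the preceding theory applies with $R$ the localization of $\co_F$ at $v$.

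A projective model of $X$ over $\co_F$ is smooth at almost all $v$. At such a place the closure $\overline V$ of a cycle $V$ determines a bivariant class $\overline V^\sharp$, and hence a Green current for $V$, which we call the \emph{model current}. Any two global models give the same model current at almost all places.

\begin{definition}
An \emph{adelic cycle} of codimension $p$ is a tuple $(V,(g_v)_v,g_\infty)$ consisting of
\begin{itemize}
\item a codimension $p$ cycle $V$ on $X$ with rational coefficients,
\item a Green current $g_v$ for $V$ at every finite place, equal to the model current for almost all $v$,
\item a Green current $g_\infty$ for $V$ on $(X\otimes_\Q\C)(\C)$ in the sense of \cite{GS90}, taken modulo $\mathrm{Im}(\partial)+\mathrm{Im}(\overline\partial)$.
\end{itemize}
\end{definition}

A $K_1$-chain $u$ determines the current $g_u$ at each finite place, and the current $-\log|u|^2$ at infinity. On any regular local model $Y$ we have
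\begin{equation}\label{regular principal}
(\dv(u),g_u)=[\dv_Y(u)^\sharp].
\end{equation}
Indeed, both sides have curvature zero and have the same component on $Y$, so Corollary \ref{cor:harmonic} applies to their difference. At almost all places $\dv_Y(u)$ is the closure of $\dv(u)$, and so $g_u$ is the model current. Thus $u$ defines an adelic cycle, again denoted $\widehat\dv(u)$.

\begin{definition}
The \emph{adelic arithmetic Chow group} $\widehat\CH^p(X)_\ad$ is the quotient of the space of codimension $p$ adelic cycles by the $\Q$-span of the $\widehat\dv(u)$.
\end{definition}

\subsection{Proof of Theorem \ref{BigThmB}}

We use two moving lemmas on the generic fiber. Fix finitely many morphisms $h_j:Q_j\to X$ from integral projective varieties, and call a closed subset of $X$ \emph{admissible} if its preimage in each $Q_j$ has codimension at least $p$.
\begin{itemize}
\item Every codimension $p$ cycle is rationally equivalent to one with admissible support.
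\item If $\dv(u)$ has admissible support, there is a $K_1$-chain $u'$, differing from $u$ by tame symbols, for which $\Sigma(u')$ is admissible.
\end{itemize}
Stratifying $X$ by the fiber dimensions of the $h_j$ reduces both statements to the case of closed immersions. The first is then Chow's moving lemma, and the second is Lemma 4.2.6 of \cite{GS90}; see also \cite{Gubler}.

Note that $\widehat\dv(u')=\widehat\dv(u)$ in the second statement. At infinity this is part of Theorem 3.3.5 of \cite{GS90}. At a finite place, a tame symbol computed on a model has divisor zero, so the divisor of its horizontal part is rationally trivial in the special fiber.

\begin{proof}[Proof of Theorem \ref{BigThmB}: the operations]
Define the product of adelic cycles meeting properly, the pullback of an adelic cycle whose support has preimage of the expected codimension, and the pushforward along a smooth morphism, one place at a time. At finite places use \S\ref{ss:star}, and at infinity use \S 2 and \S 3.6 of \cite{GS90}.

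The results are again adelic cycles. For the product, note that at almost all places the intersection of the closures of $|V|$ and $|V'|$ has no vertical component, so $\overline V^\sharp\cap\overline{V'}$ is the closure of $V\cdot V'$. For the pullback, $\phi$ extends to the smooth models at almost all places, and the preimage of the closure of $|V|$ has no vertical component. For the pushforward, $\phi$ extends at almost all places to a smooth morphism, and the proof of Lemma \ref{lem:pushforward} applies without changing the models.

Suppose that $\dv(u)$ meets the cycle $V'$ of an adelic cycle $\beta$ properly. Choose $u'$ as in the moving lemma, with $\Sigma(u')$ meeting $V'$ properly. Then
\[
\widehat\dv(u)\cdot\beta=\widehat\dv(u')\cdot\beta=\widehat\dv(u'\cdot V').
\]
The second equality holds at finite places by Corollary \ref{cor:principal}, and at infinity by Lemma 4.2.5 of \cite{GS90}. In the same way, using Theorem 4.4.2 of \cite{GS90} at infinity, the pullback of a principal adelic cycle is principal whenever it is defined. The pushforward of $\widehat\dv(u)$ is the principal cycle of the norm of $u$, by Proposition 1.4 of \cite{Fulton} and \S 3.6 of \cite{GS90}.

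By Chow's moving lemma, any two classes have representatives $\alpha$ and $\beta$ meeting properly. If $\alpha'$ and $\beta'$ are other such representatives, choose a representative $\beta''$ of the second class meeting both $\alpha$ and $\alpha'$ properly. By the previous paragraph, the products
\[
\alpha\cdot\beta,\qquad\alpha\cdot\beta'',\qquad\alpha'\cdot\beta'',\qquad\alpha'\cdot\beta'
\]
all have the same class. Thus the product descends to $\widehat\CH^*(X)_\ad$, and so do pullback and pushforward. The ring axioms, and the functoriality and multiplicativity of pullback, can be checked on representatives for which all the relevant supports have the expected codimension. There they hold at finite places by \S\ref{ss:star}, and at infinity by \S 2 and \S 4.4 of \cite{GS90}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BigThmB}: comparison with regular models]
Let $\mathcal Y$ be a regular projective model over $\co_F$. An arithmetic cycle $(\mathcal V,g_\infty)$ on $\mathcal Y$ determines an adelic cycle, given at each finite place by the class $\mathcal V^\sharp$. The divisors of vertical $K_1$-chains map to zero, and by \eqref{regular principal} the arithmetic divisors of horizontal $K_1$-chains map to principal adelic cycles. We obtain a map
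\[
\widehat\CH^*(\mathcal Y)_\Q\to\widehat\CH^*(X)_\ad .
\]
It is injective, because taking the component on $\mathcal Y$ at every finite place defines a left inverse. For cycles meeting properly on the generic fiber, the product of \S 4.2 of \cite{GS90} is given by the product with supports and the archimedean star product. Our map is therefore multiplicative, by Remark \ref{rem:products}.

Finally, an adelic cycle differs from the model currents at only finitely many places. By Proposition \ref{prop:green}, there is a single global model on which its bivariant classes are defined at every finite place. If this model is dominated by a regular model $\mathcal Y$, then Proposition \ref{prop:duality} shows that the adelic cycle is the image of its component on $\mathcal Y$.
\end{proof}

\begin{remark}
Pushing forward to $\mathrm{Spec}(F)$ and taking the arithmetic degree gives a pairing
\[
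\widehat\CH^p(X)_\ad\times\widehat\CH^{n+1-p}(X)_\ad\to\R
\]
for every $X$ of dimension $n$. On adelic cycles with disjoint supports it is the finite sum of local terms
\[
\sum_{v<\infty}\deg(g_v\star g'_v)\log|k_v|+\frac12\int g_\infty\star g'_\infty,
\]
where $k_v$ is the residue field at $v$, and each $\deg(g_v\star g'_v)$ is a rational number.
\end{remark}

\end{document}
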